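\documentclass[10pt,english]{smfart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\P{{\mathbb P}}
\def\Qb{\bar{\mathbb Q}}
\def\Gm{{\mathbb G}_{\mathrm m}}
\def\s{{\mathfrak s}}
\def\var{\mathrm{var}}

\title[Torsion and preperiodic parameters]{Torsion and preperiodic parameters: a mixed relative Manin--Mumford theorem and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative dynamical Manin--Mumford conjecture of DeMarco and Mavraki for fibered products of families of rational maps with an arbitrary abelian scheme, over a complex base of any dimension. The statement contains both the theorem of Ji and Xie behind the dynamical Andr\'e--Oort conjecture and the relative Manin--Mumford theorem of Gao and Habegger, and the proof builds on both. We also determine exactly when a product of bifurcation currents with the top power of a Betti form vanishes.

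The same method shows that, for any abelian scheme over the moduli space of rational maps, a finitely generated group of sections specializes injectively at all post-critically finite parameters outside a proper closed subset.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a smooth irreducible complex quasi-projective variety and let $A\to S$ be an abelian scheme of relative dimension $g$. Let $P$ be a section whose multiples are Zariski dense in $A$, and let $\omega$ be the pull-back by $P$ of the Betti form of $A$. Following work of Masser and Zannier~\cite{MZ} on curves, Gao and Habegger~\cite{GH} proved that the parameters at which $P$ is torsion are Zariski dense in $S$ if and only if $\omega^g\neq0$.

\medskip

Baker and DeMarco~\cite{BD} started a parallel theory in dynamics. Here one takes families $f_1,\ldots,f_m$ of rational maps of the same degree, with marked points $a_1,\ldots,a_m$ satisfying no dynamical relation. The role of $\omega$ is played by the bifurcation currents $T_1,\ldots,T_m$ of these points. Ji and Xie~\cite{JX} recently proved that, if no $f_i$ is exceptional, the parameters at which all the $a_i$ are preperiodic are Zariski dense if and only if $T_1\wedge\cdots\wedge T_m\neq0$. They deduced the dynamical Andr\'e--Oort conjecture. Recall that a rational map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or, up to sign, to a Chebyshev polynomial. A family is exceptional if its generic fiber is.

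\medskip

DeMarco and Mavraki~\cite{DM1} conjecture that both statements are instances of a single one, valid for all families of polarized endomorphisms. Their conjecture predicts in particular that the two kinds of special parameters are \emph{independent} of each other. Neither theorem says this, and the two proofs are of different natures. One relies on point counting and functional transcendence, the other on local symmetries of non-exceptional Julia sets. The equidistribution theorems on quasi-projective varieties of K\"uhne~\cite{Ku1}, Yuan and Zhang~\cite{YZ} and Gauthier~\cite{Ga1} do apply to both sides at once. However, they require a non-zero bifurcation measure, and no criterion for this was available in the mixed setting.

In this article we give such a criterion and we prove the independence.

\subsection*{Special parameters and non-degeneracy}

Fix an integer $d\geq2$.

\begin{definition}\normalfont
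A \emph{system} $\s$ over $S$ consists of the following data.
\begin{itemize}
\item Pairs $(f_1,a_1),\ldots,(f_m,a_m)$, with $m\geq0$, where $f_i$ is an algebraic family of rational maps of degree $d$ and $a_i:S\to\P^1$ is a morphism. Either $f_i$ is non-exceptional, or the pair is \emph{monomial}, meaning that $f_i(z)=z^d$ and $a_i(S)\subset\Gm$.
\item A polarized abelian scheme $A\to S$ of relative dimension $g\geq0$, with a section $P$.
\end{itemize}
The system is \emph{free} if the non-exceptional marked points jointly have a Zariski dense orbit in the generic fiber, the monomial marked points are multiplicatively independent, and $\Z P$ is Zariski dense in $A$. A parameter $t$ is \emph{special} if every $a_i(t)$ is preperiodic for $f_{i,t}$ and $P(t)$ is torsion.
\end{definition}

After a base change, a marked point of an exceptional family lifts to $\Gm$ or to an elliptic scheme, and the latter can be included in $A$. So all families of degree $d$ fit in this setting. We let
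\[N(\s):=m+g\quad\text{and}\quad\Omega(\s):=T_1\wedge\cdots\wedge T_m\wedge\omega^g.\]
The \emph{variation} $\var(\s)$ is the dimension of the image of the moduli map
\[t\longmapsto\big([f_{1,t},a_1(t)],\ldots,[f_{m,t},a_m(t)],[A_t,P(t)]\big).\]
Its target is a product of moduli spaces of rational maps with a point~\cite{DS} and of polarized abelian varieties with a point.

Let $I\subset\{1,\ldots,m\}$ and let $B\subset A$ be an abelian subscheme, possibly defined after a finite base change. The \emph{subsystem} $\s_{I,B}$ consists of the pairs $(f_i,a_i)_{i\in I}$ and of the image of $P$ in $A/B$. Finally, when $\s$ is defined over $\Qb$, we set
\[h_\s(t):=\sum_{i=1}^m\widehat h_{f_{i,t}}(a_i(t))+\widehat h_{A_t}(P(t)),\quad t\in S(\Qb).\]

Our main result is the following.

\begin{theorem}[Mixed relative Manin--Mumford]\label{tm:main}
For a free system $\s$ over $S$, the following are equivalent:
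\begin{enumerate}
\item[$(1)$] the special parameters are Zariski dense in $S$,
\item[$(2)$] the current $\Omega(\s)$ is non-zero,
\item[$(3)$] every subsystem $\s'$ of $\s$ satisfies $\var(\s')\geq N(\s')$.
\end{enumerate}
If $\s$ is defined over $\Qb$ and $\omega^g\neq0$, they are also equivalent to:
\begin{enumerate}
\item[$(4)$] for every $\varepsilon>0$, the set $\{h_\s\leq\varepsilon\}$ is Zariski dense in $S$.
\end{enumerate}
\end{theorem}

In particular, special parameters are never Zariski dense when $\dim S<m+g$. The equivalence of $(2)$ and $(3)$ is a common extension of Gao's criterion for the Betti map to be submersive~\cite{Gao} and of the non-degeneracy criterion of Ji and Xie.

The assumption $\omega^g\neq0$ in the last part involves the abelian scheme alone. The relative Bogomolov conjecture~\cite{DGH} predicts that it follows from $(4)$, and this is known for products of elliptic schemes~\cite{Ku2}. We do not prove that conjecture. What we show is that the mixed Bogomolov problem reduces to it.

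\medskip

Let us restate the result for subvarieties. Let $\Phi=(f_1,\ldots,f_m,\varphi)$ be a family of polarized endomorphisms of $(\P^1)^m\times A\to S$, where $\varphi$ is an endomorphism of $A$. Denote by $\widehat T_\Phi$ its Green current. On the geometric generic fiber, the product of $A$ with the exceptional factors is a finite quotient of an algebraic group $G$. Call a subvariety \emph{$\Phi$-special} if it is the product of a preperiodic subvariety of the non-exceptional factors with the image of a torsion coset of $G$; compare \cite[\S1.1]{DM2}.

\begin{corollary}\label{cor:DM}
Let $Z\subset(\P^1)^m\times A$ be an irreducible subvariety dominating $S$. Let $r$ be the least dimension of a $\Phi$-special subvariety containing a component of the geometric generic fiber of $Z$. If the preperiodic points of $\Phi$ are Zariski dense in $Z$, then $\widehat T_\Phi^{\,r}\wedge[Z]\neq0$.
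\end{corollary}

For these families, this is the implication of the conjecture left open in \cite{DM1}. Besides \cite{GH} and \cite{JX}, the closest earlier works are the following. DeMarco and Mavraki~\cite{DM2} allow exceptional factors, for high fiber powers of families of positive-dimensional subvarieties of $(\P^1)^m$. Nguyen-Dang~\cite{ND} studies semiabelian schemes. Over a curve, Gauthier~\cite{Ga2} characterizes Latt\`es families by the regularity of the bifurcation measure.

\medskip

The proof has three parts. We first show that an identity $T\wedge R=T\wedge R'$, where $T$ is a bifurcation current, restricts to $R=R'$ on hypersurfaces where the marked point falls on a repelling cycle. Equidistribution provides such identities. Removing the factors one at a time, we end up with a smooth bifurcation current, which forces the family to be Latt\`es.

Next, we add auxiliary marked points for a fixed Latt\`es map. This rules out a dense set of special subvarieties of codimension less than $N(\s)$, over $\C$ and on a base of any dimension, provided two suitable subsystems are non-degenerate.

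Finally, we apply the criterion of Ji and Xie on each subvariety where $P$ is torsion. If $(3)$ held and $\Omega(\s)$ vanished, it would produce exactly such a dense set. This gives the criterion, and a minimal counterexample to the theorem is then excluded by the second part.

\subsection*{Applications to the specialization of sections}

Theorem~\ref{tm:main} deals with one section at a time. When the dynamical part alone has a non-zero bifurcation measure, we can treat all linear relations between sections at once. The result is of Zilber--Pink type, and it requires no assumption on the abelian scheme.

\begin{theorem}\label{tm:spec}
Let $\s$ be a system over $\Qb$ with $g=0$, $\dim S=m\geq1$ and $\Omega(\s)\neq0$. Let $A\to S$ be any polarized abelian scheme defined over $\Qb$. Let $\Gamma\subset A(S)$ be a finitely generated group of sections defined over $\Qb$, and fix a norm on $\Gamma\otimes\R$. Then there are $\varepsilon>0$ and a proper closed subset $Z\subset S$ such that
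\[\widehat h_{A_t}(P(t))\geq\varepsilon\|P\|^2\]
for all $P\in\Gamma$ and all $t\in(S\setminus Z)(\Qb)$ with $h_\s(t)\leq\varepsilon$.
\end{theorem}

We apply this to the moduli space $\mathcal M_d$ of rational maps of degree $d$. Recall that a map is \emph{post-critically finite} (PCF) if all its critical points are preperiodic.

\begin{corollary}\label{cor:PCF}
Let $S\to\mathcal M_d$ be a dominant generically finite morphism and let $\Gamma$ be a finitely generated group of sections of an abelian scheme $A\to S$, all defined over $\Qb$. Then the PCF parameters $t$ at which $\Gamma\to A_t$ is not injective are not Zariski dense in $S$.
\end{corollary}

Outside a proper closed subset these parameters have bounded height, so specialization theorems in the style of Silverman~\cite{Si} do not apply to them.

\paragraph*{Organization of the paper}
Section~\ref{sec:local} is local and complex analytic. In Section~\ref{sec:arith} we combine it with equidistribution to bound the dimension of special subvarieties. Theorem~\ref{tm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:appl} contains the proofs of the other statements and two examples.

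\section{Local properties of bifurcation currents}\label{sec:local}

In this section, $U$ is a connected complex manifold.

\subsection{Currents with continuous potentials}

A current is \emph{admissible} if it is a positive multiple of a wedge product, possibly empty, of closed positive $(1,1)$-currents with continuous local potentials. We use the following standard facts, see \cite[Chapter~III]{Dem}.
\begin{itemize}
\item If $R$ is admissible and $\Sigma$ is closed and positive, then $R\wedge\Sigma$ is closed and positive. It depends linearly and weakly continuously on $\Sigma$.
\item Admissible currents can be pulled back by holomorphic maps. They vary continuously under locally uniform convergence of the potentials.
\item An admissible current $R$ gives no mass to proper analytic subsets. If $D$ is a hypersurface, $R\wedge[D]$ gives no mass to the singular locus of $D$.
\end{itemize}

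A \emph{dynamical pair} $(f,a)$ on $U$ is a holomorphic family $f$ of rational maps of some degree $d\geq2$, together with a holomorphic map $a:U\to\P^1$. The Green current $\widehat T$ of $f$ on $U\times\P^1$ has continuous potentials. It restricts on $\{t\}\times\P^1$ to the measure of maximal entropy $\mu_{f_t}$. Set $\xi_n(t):=f_t^{\circ n}(a(t))$. The bifurcation current of the pair is
\begin{equation}\label{eq:T}
T:=(\mathrm{id},a)^*\widehat T=d^{-n}(\mathrm{id},\xi_n)^*\widehat T,\quad n\geq0.
\end{equation}
It satisfies $T\wedge T=0$. For $f(z)=z^d$, it equals $dd^c\log^+|a|$.

\subsection{Prerepelling hypersurfaces}

Let $p(t)$ be a repelling point of period $q$ and multiplier $\lambda(t)$, depending holomorphically on $t$. Its Poincar\'e maps $\phi_t:\C\to\P^1$ can locally be chosen holomorphic in $t$. They satisfy
\[\phi_t(0)=p(t),\quad\phi_t'(0)\neq0,\quad f_t^{\circ q}(\phi_t(w))=\phi_t(\lambda(t)w).\]

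\begin{definition}\normalfont
A smooth locally closed hypersurface $H\subset U$ is \emph{prerepelling} for $(f,a)$ if it has a neighborhood $H\times\D$, with coordinates $t=(x,z)$ and $H=\{z=0\}$, on which $\xi_l(t)=\phi_t(z^e)$ for some $l\geq0$, some $e\geq1$ and some $\phi_t$ as above.
\end{definition}

The next lemma adapts an argument of Dujardin~\cite{Du}.

\begin{lemma}\label{lm:exist}
Let $R$ be an admissible current with $T\wedge R\neq0$. Then there is a prerepelling hypersurface $H$ with $R|_H\neq0$.
\end{lemma}

\begin{proof}
We replace $U$ by a small ball centered at a point of the support of $T\wedge R$. Then there are a disk $\Delta\subset\C$ and two inverse branches $\psi_{0,t},\psi_{1,t}:\Delta\to\Delta$ of an iterate of $f_t$, holomorphic in $t$, whose images have disjoint compact closures in $\Delta$. For $\epsilon\in\{0,1\}^{\mathbb N}$, let
\[\gamma_\epsilon(t):=\lim_{j\to\infty}\psi_{\epsilon_1,t}\circ\cdots\circ\psi_{\epsilon_j,t}(z),\]
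which does not depend on $z\in\Delta$. The function $\gamma_\epsilon$ is holomorphic and depends continuously on $\epsilon$. It is a repelling periodic point when $\epsilon$ is periodic.

After shrinking $U$, there is $c>0$ such that $|\gamma_\epsilon-\gamma_{\epsilon'}|\geq c^j$ whenever $\epsilon$ and $\epsilon'$ first differ at the index $j$. Let $d\epsilon$ be the uniform Bernoulli measure. It follows that $\int\log|z-\gamma_\epsilon(t)|\,d\epsilon-\log^+|z|$ is bounded. Hence the current $\Sigma:=\int[z=\gamma_\epsilon(t)]\,d\epsilon$ on $U\times\P^1$ differs from $\widehat T$ by the $dd^c$ of a bounded function.

Since $T\neq0$, no $\xi_l$ coincides identically with a $\gamma_\epsilon$. By \eqref{eq:T},
\[T=\lim_{l\to\infty}d^{-l}(\mathrm{id},\xi_l)^*\Sigma=\lim_{l\to\infty}d^{-l}\int[\xi_l=\gamma_\epsilon]\,d\epsilon.\]
Thus $R\wedge[\xi_l=\gamma_\epsilon]\neq0$ for some $l$ and $\epsilon$. This current is weakly continuous in $\epsilon$, so we can take $\epsilon$ periodic.

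Choose a point of its support at which the reduced hypersurface $\{\xi_l=\gamma_\epsilon\}$ is smooth. Near this point we can write $\xi_l(t)=\phi_t(w(t))$, where $w$ is holomorphic and vanishes exactly on that hypersurface. In suitable coordinates, $w=z^e$.
\end{proof}

\subsection{A restriction lemma}

Let $H$ be a prerepelling hypersurface. We zoom in transversally to $H$, as in Tan Lei's similarity theorem~\cite{Tan} and in \cite{Ga2}. Define $\rho_n:H\times\D\to H\times\D$ and $\Psi_x:\D\to\P^1$ by
\[\rho_n(x,z):=\big(x,\lambda(x,0)^{-n}z\big),\qquad\Psi_x(z):=\phi_{(x,0)}(z^e).\]

\begin{lemma}\label{lm:zoom}
The currents $d^{\,l+qen}\rho_n^*T$ converge, with locally uniform convergence of potentials, to a current $T_\infty$. The restriction of $T_\infty$ to $\{x\}\times\D$ is $\Psi_x^*\mu_{f_{(x,0)}}$, and its support contains $0$.
\end{lemma}

\begin{proof}
For $t=\rho_n(x,z)$, we have
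\[\xi_{l+qen}(t)=\phi_t\Big(\big(\lambda(t)/\lambda(x,0)\big)^{en}z^e\Big).\]
The ratio $\lambda(t)/\lambda(x,0)$ tends to $1$ exponentially fast, locally uniformly in $(x,z)$. So $(\mathrm{id},\xi_{l+qen})\circ\rho_n$ converges locally uniformly to $(x,z)\mapsto((x,0),\Psi_x(z))$. We conclude by \eqref{eq:T}, since $\widehat T$ has continuous potentials and $\Psi_x(0)$ lies in the Julia set.
\end{proof}

Ji and Xie also use a restriction statement along preperiodic hypersurfaces \cite[Lemma~9.1]{JX}, which they derive from a Hodge--Riemann relation. The one we need is local.

\begin{lemma}\label{lm:restrict}
Let $R$ and $R'$ be admissible currents of bidimension $(1,1)$ such that $T\wedge R=T\wedge R'$. Then $R|_H=R'|_H$ for every prerepelling hypersurface $H$.
\end{lemma}

\begin{proof}
Let $\nu:=R|_H-R'|_H$, a signed measure on $H$. The maps $\rho_n$ converge to the projection $\pi$ onto $H$. Pull back the identity by $\rho_n$, multiply it by $d^{\,l+qen}$ and let $n\to\infty$. Lemma~\ref{lm:zoom} gives $T_\infty\wedge\pi^*\nu=0$.

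Take $\chi\in\mathcal C^\infty_c(\D)$ with $\chi\geq0$ and $\chi(0)>0$, and take $\eta\in\mathcal C_c^\infty(H)$. Since $\pi^*\nu=\int[\{x\}\times\D]\,d\nu(x)$, we find
\[0=\int\eta(x)\chi(z)\,T_\infty\wedge\pi^*\nu=\int_H\eta(x)\left(\int_\D\chi\,\Psi_x^*\mu_{f_{(x,0)}}\right)d\nu(x).\]
The inner integral is a continuous and positive function of $x$. As $\eta$ is arbitrary, $\nu=0$.
\end{proof}

\subsection{Identities that force a map to be exceptional}

We use the following theorem of Zdunik~\cite{Zd}: if the measure of maximal entropy of a rational map has the same Hausdorff dimension as its Julia set, then the map is exceptional.

\begin{proposition}\label{prop:ortho}
Assume $\dim U=k+r$ with $r\geq1$. Let $\Xi$ be the product of the bifurcation currents of $k$ dynamical pairs on $U$, of arbitrary degrees. Let $(f,a)$ be one more pair, with current $T$, and let $c>0$.
\begin{enumerate}
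\item[$(i)$] If $\Xi\wedge T\wedge\omega^{r-1}=c\,\Xi\wedge\omega^r\neq0$ for a smooth closed semi-positive $(1,1)$-form $\omega$, then $f_t$ is a Latt\`es map for some $t\in U$.
\item[$(ii)$] If $r=1$ and $\Xi\wedge T=c\,\Xi\wedge dd^c\log^+|u|\neq0$ for a holomorphic function $u:U\to\C^*$, then $f_t$ is exceptional for some $t\in U$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $k\geq1$, apply Lemmas~\ref{lm:exist} and~\ref{lm:restrict} to the first factor of $\Xi$. This gives a hypersurface on which the assumption holds with that factor removed. By induction, we may assume $k=0$.

In case $(i)$, we shrink $U$ so that $\omega$ is K\"ahler. A local potential $v$ of $T$ solves the linear elliptic equation $dd^cv\wedge\omega^{r-1}=c\,\omega^r$, so it is smooth. Thus $T$ is a non-zero smooth form. We replace $U$ by a holomorphic disk on which $T$ has a positive smooth density.

In case $(ii)$, we replace $U$ by a disk on which $T$ is a positive smooth multiple of the length measure of a smooth analytic arc.

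By Lemma~\ref{lm:exist}, our disk contains a prerepelling point $t$. By Lemma~\ref{lm:zoom}, suitable multiples of the dilations of $T$ around $t$ converge to the non-zero measure $\Psi^*\mu_{f_t}$, where $\Psi:\D\to\P^1$ is non-constant. This measure is therefore a multiple of the area measure in case $(i)$, and of the length measure of a diameter in case $(ii)$.

Choose a point of its support at which $\Psi$ is locally injective. Near the image point, $\mu_{f_t}$ is equivalent to the area measure, respectively to the length measure of an analytic arc. The Julia set is covered by the iterated images of any of its non-empty open subsets. So $\mu_{f_t}$ and the Julia set both have dimension $2$, respectively $1$. By Zdunik's theorem $f_t$ is exceptional, and in the first case it is a Latt\`es map.
\end{proof}

\section{Equidistribution and special subvarieties}\label{sec:arith}

\subsection{Adelic line bundles}\label{sec:adelic}

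In this subsection, $S$ has dimension $s$ and is defined over a number field $\mathbb K\subset\C$, which we take to be non-real. A dynamical pair over $\mathbb K$ defines a nef adelic line bundle on $S$, and so does a section $P$ of a polarized abelian scheme \cite[\S6.1]{YZ}. The associated heights are $\widehat h_{f_t}(a(t))$ and $\widehat h_{A_t}(P(t))$. The curvatures on $S(\C)$ are the bifurcation current and the Betti form.

We write $\widetilde L$ for the geometric part of an adelic line bundle $\bar L$, and we normalize arithmetic intersection numbers by $[\mathbb K:\mathbb Q]$. A sequence in $S(\Qb)$ is \emph{generic} if every proper closed subset contains only finitely many of its terms. We need the following facts.
\begin{enumerate}
\item[(A1)] If $\bar L_1,\ldots,\bar L_s$ are nef, the mass of $c_1(\bar L_1)\wedge\cdots\wedge c_1(\bar L_s)$ on $S(\C)$ equals $\widetilde L_1\cdots\widetilde L_s$. See \cite{Guo} and \cite[\S5.4]{YZ}.
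\item[(A2)] If $\bar L$ is nef and $\widetilde L^s>0$, every generic sequence $(t_j)$ satisfies
\[\liminf_jh_{\bar L}(t_j)\geq\frac{\bar L^{s+1}}{(s+1)\widetilde L^s}\geq0.\]
See \cite[Theorem~5.3.3]{YZ}.
\item[(A3)] If moreover $h_{\bar L}(t_j)\to0$, the Galois orbits of the $t_j$ equidistribute on $S(\C)$ towards $c_1(\bar L)^s/\widetilde L^s$. See \cite[Theorem~5.4.3]{YZ} and also \cite{Ga1}.
\end{enumerate}

\begin{lemma}\label{lm:big}
Let $\theta$ be the curvature of a nef adelic line bundle $\bar L$, and assume $\theta^s\neq0$. Let $\omega_{\mathrm{FS}}$ be the Fubini--Study form for a projective embedding of $S$. There is $C>0$ such that
\[\int_{S(\C)}R\wedge\omega_{\mathrm{FS}}^{s-j}\leq C\int_{S(\C)}R\wedge\theta^{s-j}\]
for every product $R$ of $j\leq s$ curvatures of nef adelic line bundles. In particular, $R\neq0$ implies $R\wedge\theta^{s-j}\neq0$.
\end{lemma}

\begin{proof}
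Let $\widetilde H$ be the hyperplane class. By (A1) and Siu's inequality \cite[Theorem~5.2.2]{YZ}, $n\widetilde L-\widetilde H$ is big for large $n$. Its intersection with $s-1$ nef classes is then non-negative. Replace the factors $\widetilde H$ by $n\widetilde L$ one at a time, and use (A1) again.
\end{proof}

\begin{lemma}\label{lm:prop}
Let $\bar L_1,\ldots,\bar L_p$ be nef adelic line bundles with curvatures $\theta_1,\ldots,\theta_p$. Assume that all their heights tend to $0$ along one generic sequence. Then any two non-zero monomials of degree $s$ in $\theta_1,\ldots,\theta_p$ are proportional.
\end{lemma}

\begin{proof}
We may assume that some monomial is non-zero. Then (A3) applies to $\sum y_i\bar L_i$ for every $y\in\Z_{>0}^p$. So $(\sum y_i\theta_i)^s$ is a multiple of the limit $\mu$ of the Galois orbits, which does not depend on $y$. This expression is a polynomial in $y$, so each of its coefficients is a multiple of $\mu$.
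\end{proof}

\subsection{Special subvarieties of small codimension}

Let $\s$ be a system over $\C$. An irreducible subvariety of $S$ is \emph{special} if on it every $a_i$ is persistently preperiodic and $P$ is torsion. The expected codimension of such a subvariety is $N:=N(\s)$. We write $T_I:=\bigwedge_{i\in I}T_i$ and $[m]:=\{1,\ldots,m\}$.

\begin{proposition}\label{prop:excess}
Assume that one of the following holds:
\begin{enumerate}
\item[$(a)$] $m\geq1$, $g\geq1$, $T_{[m]}\neq0$ and $T_{[m-1]}\wedge\omega^g\neq0$;
\item[$(b)$] $g=0$, the pair $(f_1,a_1)$ is monomial, $f_m$ is non-exceptional, $T_{[m]\setminus\{1\}}\neq0$ and $T_{[m-1]}\neq0$.
\end{enumerate}
Then the special subvarieties of codimension at most $N-1$ are not Zariski dense in $S$. If moreover $\s$ is defined over $\Qb$ and $\dim S=N-1$, then $h_\s$ does not tend to $0$ along any generic sequence.
\end{proposition}

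\begin{proof}
Let $R_1$ and $R_2$ be the two non-zero currents appearing in the assumption, in that order. Each is a product of at most $N-1$ factors. Suppose that the special subvarieties of codimension at most $N-1$ are Zariski dense.

\smallskip

We first reduce to the case where everything is defined over $\Qb$. Spread out $\s$ to a system over a smooth $\Qb$-variety $\mathcal S$, with a smooth morphism $\mathcal S\to\mathcal B$ whose fiber over a $\Qb$-generic point $b\in\mathcal B(\C)$ is $S$.

Let $V\subset S$ be a special subvariety. The preperiodicity and torsion relations that hold on $V$ define a closed subset of $\mathcal S$ over $\Qb$. Let $W$ be a component of it containing $V$. Since $b$ is generic, $W$ dominates $\mathcal B$ and $\mathrm{codim}_{\mathcal S}W\leq\mathrm{codim}_SV$. The closure of the union of these $W$ is defined over $\Qb$ and contains $S$, so it equals $\mathcal S$. The currents $R_1$ and $R_2$ are non-zero on $\mathcal S$, because their restrictions to $S$ are.

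We replace $S$ by $\mathcal S$, so that $\s$ and our dense family of special subvarieties are defined over $\Qb$. We shrink $S$ so that it is affine, say $S\subset\mathbb A^M$. Set $s:=\dim S$ and $e:=s-N+1\geq0$.

\smallskip

We now add $e$ auxiliary pairs, in the spirit of Moriwaki's polarizations~\cite{Mo2}. Fix a Latt\`es map $\ell$ defined over $\mathbb Q$. For a linear map $x=(x_1,\ldots,x_e):\mathbb A^M\to\mathbb A^e$, the pairs $(\ell,x_j)$ have bifurcation currents $x_j^*\mu_\ell$. Let $\Lambda_x$ be their product. Where $x|_S$ is a submersion,
\[R_i\wedge\Lambda_x=\int R_i\wedge[x=c]\,d\mu_\ell^{\otimes e}(c).\]
The integrand is weakly continuous in $c$, and $\mu_\ell$ has full support. So $R_i\wedge\Lambda_x\neq0$ as soon as $R_i\wedge x^*(\mathrm{Leb})\neq0$.

The mass of $R_i\wedge x^*(\mathrm{Leb})$ on a large compact set is a real polynomial function of $x$. It is not identically zero, since summing it over the coordinate projections gives a positive multiple of the mass of $R_i$ on that set. After a generic linear change of coordinates over $\Qb$, we thus have $R_i\wedge\Lambda_x\neq0$ for $i=1,2$ and for every coordinate projection $x$.

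Each of our special subvarieties has dimension at least $e$, so it dominates $\mathbb A^e$ under some coordinate projection. Fix a projection $x$ that works for a Zariski dense subfamily, and set $\Lambda:=\Lambda_x$. On each member of this subfamily, the algebraic points where $x_1,\ldots,x_e$ are preperiodic for $\ell$ are Zariski dense. Hence there is a generic sequence in $S(\Qb)$ on which $h_\s$ and the heights of the auxiliary pairs all vanish.

If instead the last assertion of the proposition fails, then $e=0$ and we are given a generic sequence along which $h_\s\to0$. We then set $\Lambda:=1$, and the rest of the proof covers both situations.

\smallskip

Exceptional maps of degree $d$ form finitely many points and curves in $\mathcal M_d$, see \cite{Mi}. So we can shrink $S$ in such a way that the non-exceptional families $f_i$ have no exceptional fiber.

In case $(b)$, Lemma~\ref{lm:prop} gives $\Xi\wedge T_m=c\,\Xi\wedge T_1\neq0$, where $\Xi=\Lambda\wedge T_2\wedge\cdots\wedge T_{m-1}$. This contradicts Proposition~\ref{prop:ortho}~$(ii)$.

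In case $(a)$, let $\theta:=\sum_jx_j^*\mu_\ell+\sum_iT_i+\omega$. Since $\Lambda\wedge R_2$ is a non-zero measure, $\theta^s\neq0$. The square of a bifurcation current vanishes, so Lemma~\ref{lm:big} gives
\[\Lambda\wedge T_{[m]}\wedge\omega^{g-1}=\Lambda\wedge R_1\wedge\theta^{g-1}\neq0.\]
Set $\Xi:=\Lambda\wedge T_{[m-1]}$. By Lemma~\ref{lm:prop}, $\Xi\wedge T_m\wedge\omega^{g-1}=c\,\Xi\wedge\omega^g\neq0$. Proposition~\ref{prop:ortho}~$(i)$ then shows that some fiber of $f_m$ is a Latt\`es map. This is impossible, whether $f_m$ is non-exceptional or equal to $z^d$.
\end{proof}

\section{Non-degeneracy and density of special parameters}\label{sec:main}

We prove here Theorem~\ref{tm:main}. Its conditions are unchanged when $S$ is replaced by an \'etale cover of a dense open subset. So we assume that $A$ has a level structure and that all endomorphisms of its geometric generic fiber are defined over $S$. The same then holds for all abelian subschemes.

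\subsection{The pure cases}\label{sec:pure}

Locally on $S(\C)$, the coordinates of a logarithm of $P$ in a basis of periods define the real analytic \emph{Betti map} $\beta$, with values in $\R^{2g}$. Its fibers are complex analytic, and $P(t)$ is torsion exactly when $\beta(t)\in\mathbb Q^{2g}$. The form $\omega$ is the pull-back by $\beta$ of a constant symplectic form. Hence $\omega^g$ is non-zero at $t$ if and only if $\beta$ is a submersion at $t$. Near such a point,
\begin{equation}\label{eq:leaves}
\omega^g=\mathrm{const}\cdot\int[\beta^{-1}(b)]\,db.
\end{equation}

For $J\subset[m]$, let $\kappa_J$ be the moduli map of the pairs $(f_i,a_i)_{i\in J}$. We use the following results.
\begin{enumerate}
\item[(De)] If $T_i=0$, then $a_i$ is persistently preperiodic or $\kappa_{\{i\}}$ is constant \cite{De}.
\item[(JX1)] Assume that no $f_i$ is exceptional. Then $T_{[m]}\neq0$ if and only if three conditions hold \cite[Theorem~1.3]{JX}: each $T_i$ is non-zero; for $i\neq j$, the orbit of $(a_i,a_j)$ is Zariski dense in the generic fiber; and $\dim\kappa_J(S)\geq|J|$ for all $J\subset[m]$.
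\item[(JX2)] Assume that $\s$ is free, $g=0$ and no $f_i$ is exceptional. Then each of the conditions $(1)$ and $(4)$ implies $\dim S\geq m$ \cite[Theorem~1.4]{JX}.
\item[(Gao)] If $\Z P$ is Zariski dense, the generic real rank of $\beta$ equals
\[2\min_B\big(\dim_SB+\var(\s_{\varnothing,B})\big),\]
where $B$ runs over the abelian subschemes of $A$ \cite[Theorem~1.1]{Gao}.
\item[(GH)] If $\Z P$ is Zariski dense and $P$ is torsion at a Zariski dense set of parameters, then $\dim S\geq g$ \cite[Theorem~1.1]{GH}.
\end{enumerate}

We will restrict free systems to fibers of morphisms, using the next lemma.

\begin{lemma}\label{lm:general}
Let $\s$ be a free system without monomial pairs, and let $F$ be a component of a very general fiber of a dominant morphism $S\to S_1$. Then $\s|_F$ is free, and every abelian subscheme of $A|_F$, even after a finite base change, is the restriction of one of $A$.
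\end{lemma}

\begin{proof}
Outside a countable union of proper closed subsets of $S$, we have $\mathrm{End}(A_t)=\mathrm{End}(A)$, and no non-zero endomorphism kills $P(t)$. Next, the condition that the orbit of $(a_i(t))_i$ lies on a hypersurface of given multidegree is closed in $t$, and it fails at the generic point. So this orbit is Zariski dense outside another countable union of proper closed subsets. The variety $F$ contains a point outside both unions, and the conclusion follows.
\end{proof}

\subsection{Step 1 of the proof of Theorem~\ref{tm:main}: consequences of non-degeneracy}

Assume that $\Omega(\s)\neq0$. This current is non-zero on any dense Zariski open subset $S'$. Applying Lemma~\ref{lm:exist} $m$ times, we find a locally closed submanifold $H\subset S'(\C)$ on which all the $a_i$ are preperiodic and $\omega^g|_H\neq0$. Then $\beta|_H$ is a submersion somewhere, so it takes a rational value. This gives a special parameter in $S'$ and proves $(1)$.

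Let $\s'=\s_{I,B}$ be a subsystem and let $B'$ be a complement of $B$ up to isogeny. Up to a positive constant, $\omega^g$ is the product of the top powers of the Betti forms of $P$ in $A/B$ and in $A/B'$. Hence $\Omega(\s')\neq0$. After a generically finite base change, $\s'$ is the pull-back of a system over a variety of dimension $\var(\s')$, namely a generically finite cover of the image of its moduli map. Thus $\var(\s')\geq N(\s')$, which is $(3)$.

\subsection{Step 2 of the proof of Theorem~\ref{tm:main}: removing the monomial pairs}

In this step and the next one, we assume $(3)$ and prove $(2)$.

Let $u:S\to\Gm^n$ be the map given by the monomial marked points, and let $\s_0$ be the system obtained by deleting the monomial pairs. By $(3)$, the map $u$ is dominant, and we may assume it is a submersion. Denote by $dc$ the Haar measure of the unit torus. Then
\[\Omega(\s)=\int\Omega(\s_0)\wedge[u=c]\,dc.\]
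Almost every $c$ in the unit torus is a very general point of $\Gm^n$. Let $F$ be a component of the fiber over such a point. By Lemma~\ref{lm:general}, $\s_0|_F$ is free and its subsystems are the restrictions of the subsystems $\s'$ of $\s_0$. Let $\s''$ consist of $\s'$ and of all the monomial pairs. Then
\[\var(\s'|_F)=\var(\s'')-n\geq N(\s'')-n=N(\s').\]
So $\s_0|_F$ satisfies $(3)$. It is therefore enough to treat systems without monomial pairs.

For such a system, (De) and (JX1) give $T_{[m]}\neq0$, and (Gao) gives $\omega^g\neq0$. We are left with the case where $m\geq1$ and $g\geq1$.

\subsection{Step 3 of the proof of Theorem~\ref{tm:main}: restriction to torsion leaves}

Let $s:=\dim S$. We first show that the pairs vary enough along the fibers of $\beta$.

\begin{lemma}\label{lm:rank}
There is a dense open subset $S^\circ\subset S(\C)$, for the Euclidean topology, on which $\beta$ is a submersion and $d\kappa_J|_{\ker d\beta}$ has rank at least $|J|$ for all $J\subset[m]$.
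\end{lemma}

\begin{proof}
We may assume that each $\kappa_J$ has constant rank $v_J$. Let $F$ be a component of a very general fiber of $\kappa_J$. For every abelian subscheme $B$, condition $(3)$ gives
\[\dim_SB+\var(\s_{\varnothing,B}|_F)=\dim_SB+\var(\s_{J,B})-v_J\geq g+|J|-v_J.\]
By Lemma~\ref{lm:general} and (Gao), $\beta|_F$ has real rank at least $2(g+|J|-v_J)$ at some point. As $\dim F=s-v_J$, we have at this point
\[\dim_\C(\ker d\kappa_J\cap\ker d\beta)\leq s-g-|J|.\]
This inequality then holds outside a proper real analytic subset of $S(\C)$. The case $J=\varnothing$ says that $\beta$ is a submersion, so that $\dim_\C\ker d\beta=s-g$. The lemma follows.
\end{proof}

Let $t\in S^\circ$ be such that $nP(t)=0$ for some $n\geq1$. Such parameters are dense in $S^\circ$. The section $nP$ is transverse to the zero section at $t$. Take the irreducible component of $\{nP=0\}$ through $t$, and let $Y$ be the Zariski open subset of it where this transversality holds. We call $Y$ a \emph{torsion leaf}. It is a smooth algebraic variety of codimension $g$, and it is locally a fiber of the submersion $\beta$. By Lemma~\ref{lm:rank},
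\begin{equation}\label{eq:Y}
\dim\kappa_J(Y)\geq|J|\quad\text{for all }J\subset[m].
\end{equation}

Suppose that $\Omega(\s)=0$. The current $T_{[m]}\wedge[\beta^{-1}(b)]$ is weakly continuous in $b$. So \eqref{eq:leaves} implies that $T_{[m]}|_Y=0$ for \emph{every} torsion leaf $Y$. By \eqref{eq:Y}, (JX1) and (De), each leaf satisfies one of the following:
\begin{enumerate}
\item[$(i)$] some $a_i$ is persistently preperiodic on $Y$;
\item[$(ii)$] there are $i\neq j$ such that $T_i|_Y$ and $T_j|_Y$ are non-zero, and the orbit of $(a_i,a_j)$ is not Zariski dense over the generic point of $Y$.
\end{enumerate}

Consider case $(ii)$. The closure of the orbit contains no line $\{x\}\times\P^1$, because $a_i$ is not preperiodic. So the orbit lies on a curve that is finite over the first factor. This remains true after specialization at the points of a dense Zariski open subset $Y'\subset Y$. At a point of $Y'$, if $a_i$ has a finite orbit then so does $a_j$. By Lemma~\ref{lm:exist}, the hypersurfaces of $Y'$ on which $a_i$ is preperiodic are Zariski dense. Hence $Y$ contains a Zariski dense set of hypersurfaces on which both $a_i$ and $a_j$ are preperiodic.

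Set $I=\{i\}$ in case $(i)$ and $I=\{i,j\}$ in case $(ii)$. In both cases, $Y$ lies in the closure of the special subvarieties of the subsystem $\s_{I,0}$ of codimension
\[g+|I|-1=N(\s_{I,0})-1.\]
The torsion leaves are Zariski dense, and there are finitely many choices for $I$. So, for one of them, these special subvarieties are Zariski dense in $S$.

If $I=\{i\}$, this contradicts Proposition~\ref{prop:excess}~$(a)$, since $T_i\neq0$ and $\omega^g\neq0$. In particular, $(3)$ implies $(2)$ when $m=1$. If $I=\{i,j\}$, then $T_i\wedge\omega^g\neq0$ by the case $m=1$, and $T_i\wedge T_j\neq0$ by Step~2. This again contradicts Proposition~\ref{prop:excess}~$(a)$. We have proved that $(2)$ and $(3)$ are equivalent.

\subsection{Step 4 of the proof of Theorem~\ref{tm:main}: a minimal counterexample}

When $\s$ is defined over $\Qb$, the special parameters form a countable union of subvarieties defined over $\Qb$, so $(1)$ implies $(4)$. It remains to show that $(3)$ follows from $(1)$, and from $(4)$ when $\omega^g\neq0$.

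Suppose not. Choose a subsystem $\s'$ with $\var(\s')<N(\s')$ and with $N(\s')$ minimal. It is free, and it inherits condition $(1)$ or $(4)$ from $\s$. For $(4)$, we use that the N\'eron--Tate height on $A/B$ is bounded by a constant multiple of the one on $A$, uniformly over $S$. By Step~1, the non-vanishing of the top power of the Betti form also passes to $A/B$.

As in Step~1, after a generically finite base change, $\s'$ is the pull-back by a dominant morphism of a system over a base of dimension $\var(\s')$. This can be done over $\Qb$ if $\s$ is defined over $\Qb$. The new system has all the above properties, and we rename it $\s$. Thus
\[\dim S<N:=N(\s).\]
By minimality, every proper subsystem of $\s$ satisfies $(3)$, and hence $(2)$. There are four cases.
\begin{itemize}
\item If $m=0$, we contradict (GH) or the assumption $\omega^g\neq0$.
\item If $g=0$ and no $f_i$ is exceptional, we contradict (JX2).
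\item If $g=0$ and all pairs are monomial, the closure of the image of $(a_1,\ldots,a_m)$ in $\Gm^m$ is a torsion coset, by the theorems of Laurent~\cite{La} and Zhang~\cite{Zh}. It has dimension less than $m$, which contradicts multiplicative independence.
\item Otherwise, after renumbering the pairs, assumption $(a)$ or $(b)$ of Proposition~\ref{prop:excess} holds, since the currents appearing there are those of proper subsystems. In particular $\dim S=N-1$, so special parameters are special subvarieties of codimension $N-1$. Proposition~\ref{prop:excess} then contradicts both $(1)$ and $(4)$.
\end{itemize}
This completes the proof of Theorem~\ref{tm:main}.\qed

\section{Applications and sharpness of the assumptions}\label{sec:appl}

\subsection{Subvarieties of products}

We prove Corollary~\ref{cor:DM}. Take as a new base $S'$ a smooth dense open subset of a generically finite cover of $Z$, over which the tautological section lifts through the group $G$. We obtain marked points for the non-exceptional factors, invertible functions $u_1,\ldots,u_n$, and a section $P'$ of the product $A'$ of $A$ with the elliptic schemes covering the Latt\`es factors.

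Choose a set of non-exceptional marked points with a Zariski dense orbit, of maximal cardinality $m_0$. Choose a multiplicatively independent set of functions $u_j$, of maximal cardinality $m_1$. Finally, choose a non-zero multiple of $P'$ whose multiples are dense in an abelian subscheme of $A'$, of relative dimension $g'$. These data form a free system $\s$ over $S'$ with $N:=N(\s)=m_0+m_1+g'$. Its special parameters are Zariski dense.

By Theorem~\ref{tm:main}, $\Omega(\s)\neq0$. Each factor of $\Omega(\s)$ is bounded by a multiple of the pull-back of $\widehat T_\Phi$ to $S'$. So $\widehat T_\Phi^N\wedge[Z]\neq0$, and it is enough to check that $r\leq N$.

The orbit closure of the tuple of all non-exceptional marked points has dimension $m_0$. So this tuple lies on a preperiodic subvariety of dimension at most $m_0$. Similarly, $(u,P')$ lies on a torsion coset of dimension $m_1+g'$. Both varieties contain a Zariski dense set of preperiodic points, respectively torsion points, by \cite{Fa}. Hence they are defined over the algebraic closure of $\C(S)$. This gives $r\leq N$.\qed

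\subsection{Specialization at small parameters}

We prove Theorem~\ref{tm:spec}, with the notation of \S\ref{sec:adelic} and $s=m$. We need the arithmetic Hodge index inequality. If $\bar L$ is nef with $\widetilde L^s>0$, and if $\bar D$ is a real combination of integrable adelic line bundles, then
\begin{equation}\label{eq:hodge}
\widetilde D\cdot\widetilde L^{s-1}=0\quad\Longrightarrow\quad\bar D^2\cdot\bar L^{s-1}\leq0.
\end{equation}
On a projective arithmetic variety, with $\bar L$ ample, this is Moriwaki's theorem~\cite{Mo1}. In general, approximate $\bar L$ and $\bar D$ by model classes $\bar L_n$ and $\bar D_n$, with $\bar L_n$ ample. Apply that theorem to $\bar D_n-c_n\bar L_n$, where $c_n\to0$ is chosen to make the degree vanish, and let $n\to\infty$.

\medskip

For $P\in\Gamma$, let $\bar M_P$ be the associated nef adelic line bundle and let $\omega_P$ be its curvature. Both depend quadratically on $P$, so they extend to all $x\in\Gamma_\R:=\Gamma\otimes\R$. Each $\omega_x$ is smooth, closed and semi-positive.

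Assume the theorem fails. Then there are a generic sequence $(t_j)$ with $h_\s(t_j)\to0$ and unit vectors $x_j\in\Gamma_\R$ with $q_j(x_j)\to0$. Here $q_j$ is the quadratic form $P\mapsto\widehat h_{A_{t_j}}(P(t_j))$. Since $\Omega(\s)\neq0$, the $t_j$ have bounded Weil height by \cite[\S3.6]{Ga1}. The forms $q_j$ are then bounded, by \cite[Theorem~3.1]{CS}. After extracting a subsequence, we have $q_j\to q$ and $x_j\to x$, with $x\neq0$ and $q(x)=0$.

\smallskip

We claim that $\omega_x\neq0$. By (A1), the mass of $\omega_P\wedge\omega_{\mathrm{FS}}^{s-1}$ is the N\'eron--Tate height of $P$ over the function field of $S$. By the Lang--N\'eron theorem \cite[Chapter~6]{Lang}, the kernel of this quadratic form on $\Gamma_\R$ is spanned by sections coming from the constant part of $A$. On this kernel, $q_j$ is positive definite and independent of $j$. So $x$ does not belong to it, which proves the claim.

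\smallskip

Let $\bar L_1,\ldots,\bar L_m$ be the adelic line bundles of the pairs. Fix $y\in\Z_{>0}^m$ and set $\bar L:=\sum y_i\bar L_i$ and $\theta:=\sum y_iT_i$. By (A2), $\bar L^{s+1}=0$. Apply (A2) to $\bar L+\delta\bar M_P$ with $\delta>0$ rational, divide by $\delta$ and let $\delta\to0$. This gives
\[0\leq\bar M_P\cdot\bar L^s\leq q(P)\,\widetilde L^s,\quad P\in\Gamma.\]
By homogeneity and continuity, $\bar M_x\cdot\bar L^s=0$.

Choose $c\in\R$ such that $\bar D:=\bar M_x-c\bar L$ satisfies $\widetilde D\cdot\widetilde L^{s-1}=0$. Since $\bar M_x$ is a limit of nef classes,
\[\bar D^2\cdot\bar L^{s-1}=\bar M_x^2\cdot\bar L^{s-1}\geq0.\]
For $\eta\in\mathcal C_c^\infty(S(\C))$, let $\bar{\mathcal O}(\eta)$ be the trivial bundle with the metric $e^{-\eta}$ at the chosen place. By \eqref{eq:hodge}, the polynomial $\tau\mapsto(\bar D+\tau\bar{\mathcal O}(\eta))^2\cdot\bar L^{s-1}$ is non-positive on $\R$. It is non-negative at $0$, so its linear term vanishes. As $\eta$ is arbitrary, we get
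\[\omega_x\wedge\theta^{s-1}=c\,\theta^s.\]
The right-hand side is a multiple of $T_{[m]}$, for every choice of $y$. Hence each measure $\omega_x\wedge T_{[m]\setminus\{i\}}$ is a multiple of $T_{[m]}$.

The inequality of Lemma~\ref{lm:big} extends to $R=\omega_x$ by continuity. So one of these measures is non-zero. Proposition~\ref{prop:ortho}~$(i)$, with $r=1$, now shows that some $f_i$ has a Latt\`es fiber over every dense Zariski open subset of $S$. This is a contradiction.\qed

\begin{proof}[Proof of Corollary~\ref{cor:PCF}]
Replace $S$ by an \'etale cover of a dense open subset, carrying a family of rational maps with marked critical points. The bifurcation measure of $\mathcal M_d$ is non-zero~\cite{BB}, so the $2d-2$ critical points form a system $\s$ with $\Omega(\s)\neq0$.

The PCF parameters at which some non-zero element of $\Gamma$ vanishes form a countable union of subvarieties defined over $\Qb$. So it is enough to consider algebraic parameters, and these satisfy $h_\s(t)=0$. By Theorem~\ref{tm:spec}, outside a proper closed subset the kernel of $\Gamma\to A_t$ consists of torsion sections. In characteristic zero, a non-zero torsion section vanishes nowhere.
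\end{proof}

\subsection{Sharpness of the assumptions}

Let $E_t$ be the Legendre curve $y^2=x(x-1)(x-t)$. After a double cover, it has a non-torsion section $P_1$ with abscissa $2$.

\medskip

First, Latt\`es families must be counted with the abelian scheme. Let $f_t$ be the Latt\`es map induced by duplication on $E_t$, and let $a=2$. Then $a$ is preperiodic exactly when $P_1$ is torsion. This happens for infinitely many $t$, although $T\wedge\omega=0$ on a curve. The same example shows that Theorem~\ref{tm:spec} fails for Latt\`es families.

\medskip

Second, condition $(3)$ cannot be tested only on the whole system and on its pure subsystems. Over a cover of an open subset of $\mathbb A^3$, with coordinates $(t,\lambda,w)$, take
\[f(z)=z^2+t,\qquad a=0,\qquad A=E_t\times E_\lambda,\qquad P=(P_1,P_2),\]
where $P_2$ has abscissa $w$. This system is free and satisfies $\var(\s)=N(\s)=3$. Both $T$ and $\omega^2$ are non-zero, so the PCF parameters and the torsion parameters are each Zariski dense. But the subsystem formed by $(f,a)$ and $(E_t,P_1)$ has variation $1<2$. By Theorem~\ref{tm:main}, the parameters that are both PCF and torsion are not Zariski dense.

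\end{document}
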